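\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{paragr}[thm]{}
\newenvironment{tparagr}[1]{\begin{paragr}\textbf{#1.}\ }{\end{paragr}}

\newcommand{\oo}{$\infty$}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Str}{\mathrm{Str}}
\newcommand{\Thtld}{\widetilde{\Theta}}
\newcommand{\Cst}{C_{\mathrm{st}}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Seg}{\mathcal{S}}
\newcommand{\Loc}{\mathcal{S}_{\mathrm{loc}}}

\title[The folk model structures extend]{The folk model structures extend to
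Grothendieck $\infty$-groupoids and $\infty$-categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Grothendieck \oo-groupoids, and likewise
Grothendieck--Maltsiniotis \oo-categories, form a Quillen model category, and
that the fully faithful inclusion of the strict objects is a right Quillen
functor inducing their folk model structure. We also identify the resulting
homotopy theories. In particular, the weak $(\infty,n)$-categories of Batanin
and Leinster are equivalent to Rezk's $\Theta_n$-spaces.
\end{abstract}

\maketitle

\section*{Introduction}

Our goal is to turn Ara's theorem \cite{Ara}, according to which strict
\oo-groupoids embed fully faithfully in Grothendieck \oo-groupoids, into a
statement about homotopy theories, and to free it from the assumption that
cells are invertible. We construct a model structure on the weak objects, we
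show that it induces the known model structure on the strict ones, and we
determine the homotopy theory it presents.

A Grothendieck \oo-groupoid is a globular set equipped with the operations of a
\emph{coherator}, a theory in which compositions and coherences have been added
freely. Maltsiniotis \cite{Malt} adapted this definition to \oo-categories. The
weak \oo-categories of Batanin \cite{Bat}, in Leinster's version \cite{Lei},
are the models of one such theory. On the strict side there are two ``folk''
model structures: that of Brown and Golasi\'nski on \oo-groupoids \cite{BG,AM}
and that of Lafont, M\'etayer and Worytkiewicz on \oo-categories \cite{LMW}.

For weak \oo-groupoids, Henry \cite{Hen} reduced the homotopy hypothesis to a
conjecture on pushouts. After work in dimension $3$ \cite{Lan,HL}, this
conjecture was recently proved by OpenAI \cite{OAI}. That result concerns
cellular objects, and coherators satisfying the dimension bound used in
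\cite{Ara}. It gives a left \emph{semi}-model category equivalent to spaces.
For weak \oo-categories, Fujii, Hoshino and Maehara \cite{FHM1,FHM2,FHM3}
developed the theory of invertible cells, weak equivalences and fibrations,
with the stated aim of obtaining a model structure like Lack's on bicategories
\cite{Lack}. To our knowledge, neither a semi-model structure nor an
equivalence with the usual theory of $(\infty,n)$-categories was known.

\smallskip

We obtain a full model structure in both cases and for every coherator. In the
groupoidal case, the new points are that no cofibrancy assumption remains and
that the homotopy hypothesis holds without the dimension bound, hence for the
coherators of \cite{Malt}. In the categorical case, we prove that weak
\oo-categories are equivalent to coinductively complete Segal $\Theta$-spaces.
Those whose cells are invertible above dimension $n$ are therefore equivalent
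to $(\infty,n)$-categories in the sense of Rezk \cite{Rezk}.

The main step is to show that freely adjoining an equivalent copy of a cell is
a weak equivalence. We take the outline of the argument from \cite{OAI}:
truncate, use descending induction on the dimension $n$ of the cell, build
paths which are constant below dimension $n$, and conclude by a retract
argument. For these paths to form a model, certain complexes, which we call
ladders, must be acyclic. In \cite{OAI} the corresponding statement is proved
using inverses, which we do not have. We replace them by a gluing argument,
based on the classical fact that a subalgebra of a term algebra is a term
algebra. We then reach non-cofibrant objects by adding formally marked constant
paths to the path object, and arbitrary coherators by a lifting argument for
theories. The comparison with $\Theta$-spaces adapts Henry's idea \cite{Hen} of
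comparing left adjoints through their values on disks.

\smallskip

Sections 1 and 2 contain the definitions and the statement of the main result.
Section 3 introduces anodyne maps and cylinders. Ladders are studied in
Section~4, and the model structure is established in Section 5. Section 6
identifies its homotopy theory. The last section returns to strict objects and
completes the proof.

\smallskip

\noindent\textbf{Notation.} We write $D_m$ for the $m$-disk, a globular set, and
$\partial D_m$ for its boundary, with $\partial D_0=\varnothing$. The
\emph{faces} of a cell $u$ are its iterated sources $s_nu$ and targets $t_nu$.
A \emph{pasting scheme} is a globular sum of disks. The categories $\Theta_0$,
$\Theta$ and $\Thtld$ have the pasting schemes as objects. Their morphisms are
those of globular sets, of free strict \oo-categories and of free strict
\oo-groupoids, respectively. We use the standard theory of model categories
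\cite{Hov} and, for the comparison theorem, of $(\infty,1)$-categories
\cite{Lur}.

\section{Grothendieck $\infty$-groupoids and $\infty$-categories}

\begin{tparagr}{Free theories}
A \emph{globular theory} is a category $C$ with a functor $\Theta_0\to C$ which
is bijective on objects and preserves globular sums. Its \emph{models} are the
presheaves sending globular sums to limits. They form a locally finitely
presentable category $\Mod(C)$. The forgetful functor to globular sets
preserves filtered colimits and has a left adjoint $F=F_C$. The $m$-cells of
$F(T)$ are the morphisms $D_m\to T$ of $C$.

The theory is \emph{free} if it is the colimit of a tower
$\Theta_0=C_0\to C_1\to\cdots$ in which $C_{i+1}$ is obtained by formally
adding morphisms $f:D_m\to T$, $m\ge1$, whose source and target are given
parallel morphisms of $C_i$. We call $f$ a \emph{generator} of dimension $m$
and arity $T$. A model is then a globular set $X$ with a cell $f(c)$, having
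the prescribed boundary, for each generator $f$ and each \emph{diagram}
$c:T\to X$. A free theory is \emph{bounded} if $\dim T\le m$ for every
generator.

A morphism of models is \emph{cellular} if it is a transfinite composite of
pushouts of the maps $F(\partial D_m)\to F(D_m)$, $m\ge0$. A \emph{cofibration}
is a retract of a cellular map. A \emph{trivial fibration} is a map with the
right lifting property against cofibrations.
\end{tparagr}

\begin{lemma}\label{lem:normal}
Let $C$ be bounded. A morphism $X\to Y$ is cellular, with set of attached cells
$\Lambda$, if and only if it is injective and the following conditions hold.
\begin{enumerate}
\item The cells $f(c)$, for $f$ a generator and $c$ a diagram of $Y$ not
contained in $X$, are pairwise distinct, and $Y\setminus X$ is the disjoint
union of $\Lambda$ and the set of these cells.
\item The relation on $Y\setminus X$ which puts the cells of $c$ below $f(c)$
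is well-founded.
\end{enumerate}
In this case, for every submodel $X\subset Y'\subset Y$, the map $X\to Y'$ is
cellular. Its attached cells are the cells of $Y'\setminus X$ which are not of
the form $f(c)$ with $c$ in $Y'$.
\end{lemma}

\begin{proof}
By induction on the tower, the boundary of a generator of dimension $m$
involves only generators and cells of dimension less than $m$. Once the cells
of dimension less than $m$ are fixed, the $m$-cells of a model, sorted by their
boundaries, thus form an algebra for a many-sorted signature without equations.

Suppose the conditions hold. By induction on the dimension and well-founded
recursion, a morphism out of $Y$ amounts to a morphism out of $X$ together with
images, having the right boundaries, for the elements of $\Lambda$. This is the
universal property of the cellular map attaching $\Lambda$ in order of
dimension. Conversely, for a single attachment, one builds a model satisfying
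the conditions dimension by dimension, using formal terms as new cells. By the
first part it is the pushout. The conditions are stable under transfinite
composition, and they are inherited by $Y'$.
\end{proof}

\begin{tparagr}{Coherators}
We treat two cases together. In the \emph{groupoidal case}, $C$ is a free
theory and $K(T)$ denotes the terminal model, for every pasting scheme $T$. In
the \emph{categorical case}, $C$ is a free theory with a morphism $C\to\Theta$.
Strict \oo-categories are then models, and $K(T)$ denotes the free strict
\oo-category on $T$. In both cases there is a map $F(T)\to K(T)$, natural in
$T\in C$. We call $C$ a \emph{coherator} if all these maps are trivial
fibrations.

The \emph{standard coherator} $\Cst$ is defined by induction on $m$. It has one
generator of dimension $m$ for each $T$ with $\dim T\le m$ and each parallel
pair of $(m-1)$-cells of $F(T)$. In the categorical case, the pair is required
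to lie over the boundary of the total composite of $T$, seen as an $m$-cell of
$K(T)$, and the generator is sent to this composite. The models of the standard
categorical coherator are the Batanin--Leinster \oo-categories \cite{DFMRV}.
\end{tparagr}

\begin{tparagr}{Examples}\label{par:examples}
The groupoidal coherators are those of \cite{Malt}: every parallel pair has a
lifting. They include those of \cite{Ara}, among them $\Cst$, which are bounded
and in which a lifting $D_m\to T$ is required only if $\dim T\le m$. Indeed, if
$\dim T>m$, the $m$-dimensional source $T'\subset T$ has the same cells as $T$
below dimension $m$, and by boundedness so do $F(T')$ and $F(T)$.

In the categorical case, every cell of $K(T)$ is the total composite of a
unique pasting scheme $S\subset T$, its \emph{support}. The support of a
composite contains those of its factors. Suppose all generators are sent to
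total composites. By induction on terms, a cell of $F(T)$ whose image has
support in $S$ lies in $F(S)$. So it suffices to check the lifting property of
$F(T)\to K(T)$ on total composites, and $\Cst$ is indeed a coherator. Applied
along the tower, the same observation shows that the pairs called admissible
for \oo-categories in \cite{Malt} are the parallel pairs over the boundary of a
total composite. Maltsiniotis's coherators for \oo-categories are therefore
coherators in our sense.
\end{tparagr}

\begin{tparagr}{$C$-structures}
Let $V$ be a colimit-preserving functor from globular sets to a cocomplete
category $\A$. A \emph{$C$-structure} on $V$ is an extension of $V|_{\Theta_0}$
to $C$. It makes the globular set $\Hom(V(D_\bullet),X)$ a model, naturally in
$X$. The resulting functor $\A\to\Mod(C)$ has a left adjoint, whose composite
with $F$ is $V$.
\end{tparagr}

\begin{lemma}\label{lem:structure}
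Let $C$ be free, let $U\to V$ be a morphism of such functors, and let
$G:C\to\A$ be a functor with maps $V(T)\to G(T)$ natural on $\Theta_0$. Suppose
that $U$ has a $C$-structure making $U\to G$ natural on $C$, and that each
\[ V(\partial D_m)\amalg_{U(\partial D_m)}U(D_m)\to V(D_m) \]
has the left lifting property against each $V(T)\to G(T)$. Then $V$ has a
$C$-structure making $U\to V$ and $V\to G$ natural on $C$.
\end{lemma}

\begin{proof}
Proceed along the tower. For a generator $f:D_m\to T$, the boundary of $f$ and
the map $U(f)$ define a map from the displayed pushout to $V(T)$. Take for
$V(f)$ an extension of this map which lifts $V(D_m)\to G(D_m)\to G(T)$.
\end{proof}

\section{Invertible cells and weak equivalences}

\begin{tparagr}{Definitions}\label{par:inv}
Let $C$ be a coherator. Lifting generators one at a time gives a morphism from
the standard categorical coherator to $C$, over $\Theta$ in the categorical
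case. Every model thus has an underlying Batanin--Leinster \oo-category. In
particular, it has identities $1_x$ and composites $v\circ u$. It also has
whiskerings $e*u$ and $u*e$ of an $m$-cell $u$ by an $(n+1)$-cell $e$ along an
$n$-cell, for $m>n$. These are composites if $m=n+1$, and commute with source
and target if $m>n+1$.

The \emph{invertible} cells form the largest set of cells which contains, with
each $u:x\to y$, cells $v\circ u\to1_x$ and $u\circ v\to1_y$ for some
$v:y\to x$. We write $u^{-1}$ for such a $v$. Two cells are \emph{equivalent},
written $x\sim y$, if there is an invertible cell $x\to y$. Let $p:X\to Y$ be a
morphism.
\begin{itemize}
\item It is a \emph{weak equivalence} if, for every $b:\partial D_m\to X$,
$m\ge0$, and every cell $y$ with boundary $pb$, there is a cell $x$ with
boundary $b$ such that $px\sim y$.
\item It \emph{lifts equivalences in dimension $m$} if, for every $m$-cell $x$,
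each invertible cell with source $px$ is the image of an invertible cell with
source $x$.
\item It is an \emph{$n$-fibration} if it lifts equivalences in all dimensions
$m\ge n$, and a \emph{fibration} if it is a $0$-fibration.
\end{itemize}
By coinduction, trivial fibrations reflect invertibility. They are thus
fibrations and weak equivalences. Weak equivalences are closed under retracts
and transfinite composition.

These notions do not depend on the chosen Batanin--Leinster structure. Indeed,
since $F(T)\to K(T)$ is a trivial fibration, parallel cells of $F(T)$ with the
same image are equivalent for any choice. Two choices therefore give equivalent
composites and identities, hence the same invertible cells. In the groupoidal
case all cells of positive dimension are invertible, because this holds in
$F(D_m)$. The weak equivalences are then those defined by homotopy groups
\cite[Theorem 4.18]{AraHom}.

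Finally, a \emph{witness} for $u:x\to y$ consists of cells $u',u'':y\to x$,
cells $\lambda:u'\circ u\to1_x$ and $\rho:u\circ u''\to1_y$, and, recursively,
witnesses for $\lambda$ and $\rho$.
\end{tparagr}

The following results, parts of which were used above, are all we need about
Batanin--Leinster \oo-categories.

\begin{thm}[Fujii--Hoshino--Maehara]\label{thm:FHM}\
\begin{enumerate}
\item The relation $\sim$ is an equivalence relation, compatible with
composition and invertibility. Composition is associative and unital up to
$\sim$, and inverses are invertible. If $f$ is a generator of $\Cst$ of
dimension $m$ and all $m$-cells of $c$ are invertible, then $f(c)$ is
invertible.
\item Weak equivalences satisfy two-out-of-three.
\item Let $e$ be an invertible $(n+1)$-cell and let $m>n$. Let $b$ be a
boundary for $m$-cells whose $n$-source is the target of $e$. For every
$m$-cell $w$ with the whiskered boundary $b*e$, there is a cell $v$ with
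boundary $b$ such that $v*e\sim w$. Moreover, $v$ is invertible if and only if
$w$ is. The same holds for whiskering on the other side.
\item A cell is invertible if and only if it has a witness.
\end{enumerate}
\end{thm}

\begin{proof}
See \cite[Section 3]{FHM1} for (1) and \cite[Section 3]{FHM2} for (2). For (3),
see \cite[Theorem~3.2.14]{FHM2} and \cite[Section 2.3]{FHM3}. For (4), see
\cite[Section 3]{FHM3}.
\end{proof}

\begin{tparagr}{Segal $\Theta$-spaces}
A \emph{Segal $\Theta$-space} is a presheaf of spaces $Y$ on $\Theta$ sending
globular sums to homotopy limits. The spaces $Y_m=Y(D_m)$ carry identities and
compositions, so invertible cells can be defined as above. They form a union of
components $Y_{m+1}^{\inv}\subset Y_{m+1}$. We call $Y$ \emph{coinductively
complete} if the identity-cell map $Y_m\to Y_{m+1}^{\inv}$ is an equivalence
for all $m\ge0$ (compare \cite{ORW}).
\end{tparagr}

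\begin{tparagr}{Strict objects}
Let $\Str$ be the category of strict \oo-groupoids or of strict \oo-categories,
according to the case, with its folk model structure. In the groupoidal case
there is a morphism $C\to\Thtld$, since free strict \oo-groupoids on pasting
schemes are weakly contractible \cite[Theorem 6.1]{Ara}. It is unique for the
coherators of \cite{Ara}, and in general we choose one. Restriction along
$C\to\Thtld$ or $C\to\Theta$ defines a functor $\iota:\Str\to\Mod(C)$.
\end{tparagr}

Here is the main result. Its proof is completed in Section~\ref{sec:strict}.

\begin{thm*}
Let $C$ be a groupoidal or categorical coherator.
\begin{enumerate}
\item The cofibrations, weak equivalences and fibrations form a combinatorial
model structure on $\Mod(C)$, in which every object is fibrant.
\item The functor $\iota:\Str\to\Mod(C)$ is fully faithful and right Quillen.
It preserves and reflects weak equivalences and fibrations.
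\item The $(\infty,1)$-category presented by $\Mod(C)$ is equivalent to that of
spaces in the groupoidal case, and to that of coinductively complete Segal
$\Theta$-spaces in the categorical case. The equivalence sends $\iota X$ to
$\Map_{\Str}(\ast,X)$ and to $T\mapsto\Map_{\Str}(K(T),X)$, respectively.
\item In the categorical case, for every $n\ge0$, it identifies the models
whose cells of dimension greater than $n$ are invertible with Rezk's complete
Segal $\Theta_n$-spaces.
\end{enumerate}
\end{thm*}

\section{Anodyne maps and cylinders}

\begin{tparagr}{Anodyne maps}
Let $E_m$ be the model corepresenting $(m+1)$-cells with a witness. The source
of the universal cell defines a cellular map $j_m:F(D_m)\to E_m$, attaching
cells of dimension at least $m$. It has a retraction $r_m$ sending the
universal cell to an identity.

A map is \emph{$n$-anodyne} if it is a retract of a transfinite composite of
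pushouts of the $j_m$, $m\ge n$. It is \emph{anodyne} if it is $0$-anodyne.
Anodyne maps have retractions, so every morphism extends along them. The first
assertion below is due to \cite{FHM3} for $n=0$.
\end{tparagr}

\begin{lemma}\label{lem:fib}
The $n$-fibrations are the maps with the right lifting property against the
$j_m$, $m\ge n$. An $n$-fibration which is a weak equivalence and is bijective
below dimension $n$ is a trivial fibration.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:FHM}(4), a map with this lifting property is an
$n$-fibration. Conversely, let $p$ be an $n$-fibration and let $u:x\to y$ be an
invertible cell of dimension greater than $n$. We must lift a witness for $pu$.
By symmetry and recursion, it suffices to lift a pair
$(u',\lambda:u'\circ pu\to1_{px})$, with $\lambda$ invertible, to a pair of the
same kind.

Choose an invertible cell $\mu:v\circ u\to1_x$. Theorem~\ref{thm:FHM}(3) gives
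an invertible $\beta:pv\to u'$ with $\beta*pu\sim\lambda^{-1}\circ p\mu$. Lift
it to an invertible $\bar\beta:v\to\bar u'$. The invertible cell
$\mu\circ(\bar\beta*u)^{-1}:\bar u'\circ u\to1_x$ has image equivalent to
$\lambda$. Lifting this equivalence gives the required cell over $\lambda$.

For the second assertion, a lifting problem in dimension at least $n$ has a
solution up to equivalence. Lifting that equivalence gives an exact solution.
\end{proof}

\begin{tparagr}{Truncation}
Until Proposition~\ref{prop:standard} inclusive, $C=\Cst$. For $k\ge1$, let
$M_k$ be the category of $k$-truncated globular sets equipped with the
operations of dimension at most $k$. Put $M_\infty=\Mod(C)$. Truncation
$M_\infty\to M_k$ preserves colimits, since it has a fully faithful right
adjoint, the coskeleton. This adjoint gives a unique cell to every boundary
above dimension $k$.

We define the notions of \ref{par:inv} in $M_k$ through the coskeleton. Thus
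parallel $k$-cells are equivalent. We keep the notation $F$, $E_m$, $j_m$ for
the truncations, and use them to define cellular and anodyne maps.
Lemmas~\ref{lem:normal} and~\ref{lem:fib} and Theorem~\ref{thm:FHM} hold in
$M_k$. By Lemma~\ref{lem:normal}, $n$-anodyne maps are bijective below
dimension $n$.

For finite $k$, we regard a strict \oo-category as an object of $M_k$ by
truncating it \emph{and identifying parallel $k$-cells}. The maps
$F(T)\to K(T)$ remain trivial fibrations. An object of $M_k$ is \emph{rigid} if
equivalent cells are equal. This holds for any strict \oo-category in which the
existence of cells $x\to y$ and $y\to x$ implies $x=y$, and in particular for
$K(T)$. \emph{A weak equivalence with rigid target is a trivial fibration.}

An object is \emph{$n$-good} if every $n$-anodyne map out of it is a weak
equivalence. By two-out-of-three, an $n$-anodyne extension of an $n$-good
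object is $n$-good.
\end{tparagr}

\begin{lemma}\label{lem:retract}
Let $i$ be a cofibration with $n$-good source. If $i$ is a weak equivalence and
is bijective below dimension $n$, then it is $n$-anodyne.
\end{lemma}

\begin{proof}
Factor $i$ as an $n$-anodyne map followed by an $n$-fibration. The second
factor is a trivial fibration by Lemma~\ref{lem:fib}, so $i$ is a retract of
the first.
\end{proof}

\begin{lemma}\label{lem:cyl}
Let $n\le k$ and suppose that all $F(T)$ are $n$-good in $M_k$. There is a
colimit-preserving functor $I$ from globular sets to $M_k$, with maps
$i_0,i_1:F\to I$ and a common retraction $\pi$, having the following
properties.
\begin{enumerate}
\item For $m<n$, we have $I(D_m)=F(D_m)$. For $m\ge n$, the map
\[ b_m:B_m=I(\partial D_m)\amalg_{F(\partial D_m\amalg\partial D_m)}
F(D_m\amalg D_m)\to I(D_m) \]
is cellular, and $\pi$ sends its attached cells outside
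$F(\partial D_n)\subset F(D_m)$.
\item For $A\subset A'$ and either $i_\epsilon$, the map
$I(A)\amalg_{F(A)}F(A')\to I(A')$ is $n$-anodyne.
\item Call a map $h:I(D_m)\to X$ a \emph{homotopy} from $hi_0$ to $hi_1$. If
$m\ge n$, either end of $h$ can be replaced by an equivalent cell, without
changing the other end or the restriction to $I(\partial D_m)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\ge n$, we define $I(D_m)$ inductively by factoring $B_m\to F(D_m)$ as a
cellular map followed by a trivial fibration. In the small object argument, we
attach cells only over cells outside $F(\partial D_n)$. By
Lemma~\ref{lem:normal}, the preimage of $F(\partial D_n)$ then remains
$F(\partial D_n)$, so the omitted lifting problems already have solutions. This
gives (1).

It suffices to prove (2) for $\partial D_m\subset D_m$, which we do by
induction on $m$. The source of the map is an $n$-anodyne extension of $F(D_m)$
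by the inductive hypothesis. It is therefore $n$-good, and the map is a weak
equivalence by two-out-of-three. Apply Lemma~\ref{lem:retract}.

For (3), glue $E_m$ to the chosen end of $I(D_m)$. The result $Y$ is an
$n$-anodyne extension of $F(D_m)$, so $\pi$ and $r_m$ induce a trivial
fibration $Y\to K(D_m)$. The map $B_m\to Y$ which uses the other end of $E_m$
lies over the same map to $K(D_m)$ as $b_m$. It therefore extends to $I(D_m)$.
Compose this extension with the map $Y\to X$ given by $h$ and a witness.
\end{proof}

A map out of $I(A)$ will be called \emph{constant} if it factors through $\pi$.

\section{Ladders are acyclic}\label{sec:ladders}

In this section we work in $M_k$, with $0\le n<k<\infty$, and we assume that
every cofibrant object is $(n+1)$-good. Let $I$ be given by Lemma~\ref{lem:cyl}
for $n+1$.

\begin{tparagr}{Paths}
For a model $X$, we define a $k$-truncated globular set $\Gamma X$. Below
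dimension $n$, it agrees with $X$. Its $n$-cells are the $(n+1)$-cells of $X$.
For $m>n$, an $m$-cell with $n$-source $e$ and $n$-target $e'$ consists of
\begin{itemize}
\item $m$-cells $u,d,v$ of $X$ such that $e:s_nu\to s_nv$ and
$e':t_nu\to t_nv$;
\item a homotopy from $e'*u$ to $d$ and a homotopy from $v*e$ to $d$.
\end{itemize}
Faces of dimension greater than $n$ are taken componentwise. There are
projections $p_0,p_1:\Gamma X\to X$. They are given by the source and target in
dimension $n$, and by $u$ and $v$ above. The formula
$\Hom(W(A),X)=\Hom(A,\Gamma X)$, with $A$ truncated on the right, defines a
colimit-preserving functor $W$ from globular sets to $M_k$.
\end{tparagr}

\begin{tparagr}{Ladders}
A \emph{slot} of a pasting scheme $T$ is a parallelism class $\sigma$ of
$n$-cells. It can be written $x_0,\dots,x_r$, in such a way that every higher
cell with $n$-source in $\sigma$ goes from some $x_{i-1}$ to $x_i$. For given
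$i$, these higher cells and their faces form a pasting scheme $S_i$.

The model $W(T)$ is obtained from the free model on the cells of $T$ of
dimension less than $n$ by attaching one \emph{ladder} for each slot. The
ladder has $r$ squares
\[
\xymatrix@C=4pc{
(i-1,0)\ar[r]^{u}\ar[d]_{e_{i-1}}\ar[dr]^{d} & (i,0)\ar[d]^{e_i}\\
(i-1,1)\ar[r]_{v} & (i,1).
}
\]
Its vertices are $n$-cells, and its vertical edges $e_0,\dots,e_r$ are
$(n+1)$-cells. Each horizontal or diagonal edge is a copy of the cells of $S_i$
of dimension greater than $n$. Each triangle is a copy of the cells attached to
the two ends of $I(S_i)$.

We number the vertical and diagonal edges from $0$ to $2r$, from left to right,
so that $e_i$ has number $2i$. Edge number $p$ lies on a unique directed edge
path $\gamma_p$ from $(0,0)$ to $(r,1)$. Consecutive paths are separated by one
triangle.
\end{tparagr}

\begin{tparagr}{Strict ladders}\label{par:strict}
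In the groupoidal case, let $G(T)$ be the terminal model. Consider now the
categorical case. Given strict \oo-categories $H_\sigma$ indexed by the slots
of $T$, we define $T\langle H\rangle$ by induction on $n$. If $n=0$, there is
one slot and $T\langle H\rangle=H_\sigma$. If $n>0$, let $0,\dots,l$ be the
objects of $T$, and let $T_i$ be the pasting scheme of cells from $i-1$ to $i$,
with dimensions lowered by one. Then $T\langle H\rangle$ has the same objects
as $T$, with
\[ \Hom(a,a')=\prod_{a<i\le a'}T_i\langle H\rangle\quad\text{for }a\le a', \]
and no cells from $a$ to $a'$ if $a>a'$. Induction on $n$ gives the following
properties.
\begin{itemize}
\item A strict functor $T\langle H\rangle\to X$ consists of a globular map on
the cells of $T$ of dimension less than $n$ and, for each $\sigma$, a functor
from $H_\sigma$ to the corresponding $n$-fold hom of $X$.
\item Each non-empty $n$-fold hom of $T\langle H\rangle$ is the product of the
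$H_\sigma$ over a set of slots, which its cells are said to \emph{involve}.
Cells of dimension less than $n$ and their identities involve no slot.
Compositions along cells of dimension at least $n$ are coordinatewise. In the
other compositions, the factors involve disjoint sets of slots and their
coordinates are juxtaposed.
\end{itemize}

We have $K(T)=T\langle K(T_\sigma)\rangle$, where $T_\sigma$ consists of the
cells in or above $\sigma$, with dimensions lowered by $n$. Writing $[1]$ for
the category $0\to1$, we set
\[ G(T)=T\langle K(T_\sigma)\times[1]\rangle. \]
For a strict \oo-category $X$, let $X'$ be obtained by replacing each $n$-fold
hom $H$ by the exponential $H^{[1]}$. Since $(-)^{[1]}$ preserves products,
$X'$ is a strict \oo-category, and $\Hom(G(T),X)=\Hom(K(T),X')$. Hence $G$ is a
functor on $\Theta$, with two natural maps from $K$. A cell of $X'$ of
dimension greater than $n$ gives cells $e,e',u,v$ with $e'*u=v*e$. Using
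constant homotopies, it gives a cell of $\Gamma X$. This defines maps
$W(T)\to G(T)$ in $M_k$, natural on $\Theta_0$.

If a cell $g$ of $G(T)$ involves $\sigma$, the $\sigma$-coordinates of its
$n$-source and $n$-target are elements $s_\sigma g\le t_\sigma g$ of the poset
$\{0,\dots,r\}\times\{0,1\}$. We use the same words and notation for cells of
$W(T)$, through their images. The attached cells of the ladder of $\sigma$
involve only $\sigma$. Those of the triangles of the $i$-th square go from
$(i-1,0)$ to $(i,1)$, by Lemma~\ref{lem:cyl}(1) and the observation on supports
in~\ref{par:examples}.

Generators act on $G(T)$ as total composites. The description of compositions
therefore gives, for every generator $f$ and diagram $c$:
\begin{enumerate}
\item[$(\dagger)$] The cell $f(c)$ involves $\sigma$ if and only if some cell
of $c$ does. The cells of $c$ involving $\sigma$ are then those in or above a
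single slot of the arity of $f$. The $\sigma$-coordinates of the $n$-cells of
that slot form a non-decreasing sequence from $s_\sigma f(c)$ to
$t_\sigma f(c)$.
\end{enumerate}
\end{tparagr}

\begin{prop}\label{prop:ladder}
The map $W(T)\to G(T)$ is a trivial fibration.
\end{prop}

\begin{proof}[Proof in the categorical case]
For $p\le q$, the \emph{region} $[p,q]$ of a ladder consists of the paths
$\gamma_p,\dots,\gamma_q$ and the triangles between them. A choice of a region
in each ladder defines a subcomplex of $W(T)$. This subcomplex maps to the
rigid object $T\langle H\rangle\subset G(T)$, where $H_\sigma$ is the full
subcategory of $K(T_\sigma)\times[1]$ on the vertices of the region. We prove
that all these maps are trivial fibrations, by induction on the total number of
triangles.

If there is no triangle, the map is $F(T')\to K(T')$ for a pasting scheme $T'$.
Otherwise choose a slot $\sigma$ whose region $[p,q]$ has $p<q$. Keeping the
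other regions fixed, write the map as $W_{p,q}\to G_{p,q}$. If $p$ is odd, then
$G_{p+1,q}=G_{p,q}$, and $W_{p+1,q}\to W_{p,q}$ adds a triangle together with
its diagonal. This is a pushout of some $i_0:F(S_i)\to I(S_i)$, hence a weak
equivalence, and we are done. The case where $q$ is odd is symmetric.

Suppose then that $p=2j$ and $q$ are even. Put
\[ Y=W_{p,q},\qquad Z=W_{p+1,q},\qquad A=W_{p,p+1},\qquad B=W_{p+1,p+1}. \]
We have $Y=Z\amalg_BA$ and $B=Z\cap A$. The inductive hypothesis applies to
$Z$, $A$ and $B$. The only vertex of $Y$ outside $Z$ is $b=(j,1)$. Say that a
cell $g$ is \emph{one-sided} if it does not involve $\sigma$, or
$t_\sigma g\le b$, or $b\le s_\sigma g$. Faces of one-sided cells are
one-sided.

\emph{Every one-sided cell of $Y$ lies in $A$.} Indeed, the one-sided attached
cells in the ladder of $\sigma$ are those of $\gamma_p$, and the attached cells
outside this ladder belong to $B$. If $f(c)$ is one-sided, then so are all the
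cells of $c$, by $(\dagger)$. The claim follows by induction on terms.

Let $Y^\circ$ be the preimage of $G_{p+1,q}$ in $Y$, and put
$A^\circ=A\cap Y^\circ$. We claim that
\begin{equation}\label{eq:glue}
Y^\circ=Z\amalg_BA^\circ.
\end{equation}
By Lemma~\ref{lem:normal}, the maps $Z\to Y^\circ$ and $B\to A^\circ$ are
cellular, and it suffices to see that they have the same attached cells. An
attached cell of the first is either an attached cell of $Z\to Y$, hence lies
in $A$, or has the form $f(c)$ with $c$ not contained in $Y^\circ$. In the
latter case, some $n$-cell of $c$ has $\sigma$-coordinate $b$. By $(\dagger)$
all cells of $c$ are one-sided, so $c$ is contained in $A$. In both cases we
have an attached cell of $B\to A^\circ$. The converse holds because
$f(c)\in A$ forces $c$ to lie in $A$.

The map $A^\circ\to G_{p+1,p+1}$ is a pullback of $A\to G_{p,p+1}$, hence a
trivial fibration. So is $B\to G_{p+1,p+1}$. Thus $B\to A^\circ$ is a weak
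equivalence. It is bijective in dimensions at most $n$: by $(\dagger)$ and
induction on terms, a cell of $A\setminus B$ in these dimensions is an $n$-cell
with $\sigma$-coordinate $b$. By Lemma~\ref{lem:retract}, it is
$(n+1)$-anodyne. By \eqref{eq:glue}, $Z\to Y^\circ$ is then a weak equivalence.
It follows that $Y^\circ\to G_{p+1,q}$ is a trivial fibration.

Finally, let $g$ be a cell of $G_{p,q}$ with a lift of its boundary to $Y$. If
$g$ lies in $G_{p+1,q}$, it can be lifted in $Y^\circ$. Otherwise $s_\sigma g$
or $t_\sigma g$ equals $b$. Then $g$ is one-sided and lies in $G_{p,p+1}$. The
lifted boundary lies in $A$, so $g$ can be lifted in $A$.
\end{proof}

\begin{proof}[Proof in the groupoidal case]
Here we use the argument for trees from \cite{OAI}. Call a model
\emph{contractible} if its map to the terminal model is a trivial fibration. A
\emph{zigzag} is a globular set $A$ obtained from a pasting scheme $T'$ by
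reversing some $(n+1)$-cells which are not faces of other cells.

We claim that $F(A)$ is contractible. Sending the reversed cells to inverses
defines maps $F(A)\to F(T')\to F(A)$. Their composite $\varphi$ sends each
reversed cell $e$ to an equivalent cell and fixes the other cells of $A$. Form
$A'$ by gluing to each such $e$ a copy of $D_{n+2}$ along its source. The two
ends of these disks give two maps $F(A)\to F(A')$. They are $(n+1)$-anodyne,
because both maps $F(D_{n+1})\to F(D_{n+2})$ are so by Lemma~\ref{lem:retract}.
Cells $e\to\varphi e$ define a map $F(A')\to F(A)$ restricting to the identity
and to $\varphi$. Hence $\varphi$ is a weak equivalence. Since it factors
through the contractible model $F(T')$, the claim follows.

The vertical and diagonal edges of all the ladders, with the cells of dimension
less than $n$, form a zigzag $A$. A triangle with its three edges and their
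faces is contractible, being an $(n+1)$-anodyne extension of the free model on
a pasting scheme, namely its horizontal and vertical edges. Its vertical and
diagonal edges form a zigzag, whose inclusion is $(n+1)$-anodyne by
Lemma~\ref{lem:retract}. The model $W(T)$ is obtained from $F(A)$ by pushouts
of these inclusions, so it is contractible.
\end{proof}

\begin{prop}\label{prop:paths}
Let $\Gamma^\times X\subset\Gamma X$ be the largest globular subset whose
$n$-cells are invertible $(n+1)$-cells of $X$. It is a model, naturally in $X$,
and $p_0,p_1:\Gamma^\times X\to X$ are morphisms and trivial fibrations.
\end{prop}

\begin{proof}
Let $U(A)$ corepresent the pairs of maps $A\to X$ which agree below dimension
$n$. Since $C$ is bounded, the operations of $X\times X$ give $U$ a
$C$-structure. The projections define a map $U\to W$. The maps displayed in
Lemma~\ref{lem:structure} are isomorphisms for $m<n$ and are cellular for
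$m\ge n$. That lemma and Proposition~\ref{prop:ladder} make $\Gamma X$ a model
and $p_0,p_1$ morphisms.

If $\dim T\le n$, the only attached $(n+1)$-cells of $W(T)$ are the vertical
edges. By Theorem~\ref{thm:FHM}(1), a morphism $W(T)\to X$ which sends them to
invertible cells does the same for all $(n+1)$-cells. So $\Gamma^\times X$ is
closed under generators of dimension $n$. The $n$-faces of the higher
generators involve only generators of dimension at most $n$. Hence
$\Gamma^\times X$ is a submodel.

Consider a lifting problem for $p_0$ in dimension $m$. If $m<n$ there is
nothing to do, and if $m=n$ an identity is a solution. If $m>n$, we are given
$u$ and the boundaries of all the other components. By Lemma~\ref{lem:cyl}(2),
extend the first homotopy starting from $e'*u$. This defines $d$. Extend the
second homotopy starting from its end $d$. Its other end is a cell $w$.
Theorem~\ref{thm:FHM}(3) gives $v$ with the required boundary and $v*e\sim w$.
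By Lemma~\ref{lem:cyl}(3), we can replace $w$ by $v*e$. The argument for $p_1$
is symmetric.
\end{proof}

\section{Anodyne maps are weak equivalences}

\begin{prop}\label{prop:trunc}
For finite $k$, every cofibrant object of $M_k$ is $0$-good.
\end{prop}

\begin{proof}
We show by descending induction on $n\le k$ that cofibrant objects are
$n$-good. A $k$-anodyne map is bijective below dimension $k$ and has a
retraction. As parallel $k$-cells are equivalent, it is a weak equivalence.

Let $n<k$, assume the result for $n+1$, and let $i:X\to Y$ be $n$-anodyne with
$X$ cofibrant. Put $Q=X\times_{Y,p_1}\Gamma^\times Y$. By
Proposition~\ref{prop:paths}, $Q\to X$ is a trivial fibration, and
$p_0:\Gamma^\times X\to X$ has a section $s$. Set
$t=(p_1s,\Gamma^\times(i)s):X\to Q$. Then $p_0t=i$, and $t$ is a weak
equivalence because $p_1s$ is one.

The map $p_0:Q\to Y$ lifts equivalences in dimension $n$. Indeed, let
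$(x,e:y\to ix)$ be an $n$-cell of $Q$ and let $u:y\to y'$ be invertible. Put
$e'=e\circ u^{-1}$, $v=1_{ix}$ and $d=e'\circ u$. Since $v\circ e\sim d$,
constant homotopies and Lemma~\ref{lem:cyl}(3) complete these data to an
$(n+1)$-cell of $Q$ over $1_x$. This cell is invertible because $Q\to X$ is a
trivial fibration.

Factor $t$ as a cofibration $X\to Q'$ followed by a trivial fibration. Then
factor $Q'\to Y$ as an $(n+1)$-anodyne map $Q'\to Q''$ followed by an
$(n+1)$-fibration. By the inductive hypothesis, $X\to Q''$ is a weak
equivalence. As $Q'$ and $Q''$ have the same $n$-cells, $Q''\to Y$ still lifts
equivalences in dimension $n$, so it is an $n$-fibration. By
Lemma~\ref{lem:fib}, $i$ lifts against it and is thus a retract of $X\to Q''$.
\end{proof}

\begin{tparagr}{Removing the truncation}\label{par:untrunc}
We return to $M_\infty$. The invertible cells of $K(T)$ are identities, so maps
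to $K(T)$ extend \emph{uniquely} along anodyne maps. Let $F(T)\to Y$ be
anodyne. By Proposition~\ref{prop:trunc}, the induced map $Y\to K(T)$ becomes a
trivial fibration in each $M_k$ with $k$ finite. It therefore has the lifting
property in dimensions less than $k$, for all $k$, and is a trivial fibration.
Hence $F(T)$ is $0$-good.

From now on, $I$ denotes the functor of Lemma~\ref{lem:cyl} for $n=0$ and
$k=\infty$. By uniqueness of extensions, every map $I(A)\to K(T)$ is constant.
\end{tparagr}

\begin{tparagr}{Marked paths}
For a model $X$, let $PX$ be the following globular set. An $m$-cell is a pair
$(A,h)$, where $A$ is a globular subset of $D_m$ and $h:I(D_m)\to X$ is a
homotopy which is constant on $I(A)$. Faces are given by restriction. The ends
of $h$ define $p_0,p_1:PX\to X$. Constant homotopies with $A=D_m$ define a
common section $\delta:X\to PX$.
\end{tparagr}

\begin{prop}\label{prop:marked}
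The globular set $PX$ is a model, naturally in $X$, in such a way that
$\delta$, $p_0$ and $p_1$ are morphisms. The maps $p_0$ and $p_1$ are trivial
fibrations.
\end{prop}

\begin{proof}
For $A\subset T$, put $I(T,A)=I(T)\amalg_{I(A)}F(A)$. Then
\[ \Hom(T,PX)=\coprod_{A\subset T}\Hom(I(T,A),X). \]
The map $i_0:F(T)\to I(T,A)$ is a pushout of a map of Lemma~\ref{lem:cyl}(2).
By \ref{par:untrunc}, $I(T,A)\to K(T)$ is a trivial fibration.

We define the operations along the tower of $C$. For a generator $f:D_m\to T$,
it suffices by the Yoneda lemma to define $f(c_A)$ for each universal diagram
$c_A:T\to P(I(T,A))$. If $A=T$, then $I(T,A)=F(T)$ and we set
$f(c_A)=\delta(f)$. This has the right boundary, because $\delta$ preserves the
earlier operations. If $A\ne T$, the prescribed boundary is a pair $(A',h')$
with $A'\subset\partial D_m$. The map $h'$ and the cells $i_0f,i_1f$ define a
map $B_m\to I(T,A)$. Its composite with $I(T,A)\to K(T)$ factors through
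$B_m\to F(D_m)$, since homotopies in $K(T)$ are constant. It therefore extends
to a homotopy $h:I(D_m)\to I(T,A)$, and we set $f(c_A)=(A',h)$.

The last assertion follows from Lemma~\ref{lem:cyl}(2): extend the boundary
homotopy from the given end, and keep the subset $A'\subset\partial D_m$.
\end{proof}

\begin{prop}\label{prop:standard}
Every anodyne map of $\Mod(\Cst)$ is a weak equivalence.
\end{prop}

\begin{proof}
It suffices to treat a pushout $i:X\to Y$ of some $j_m$. Let $r:Y\to X$ be the
retraction induced by $r_m$. The map $E_m\to K(D_m)$ is a trivial fibration,
and homotopies in $K(D_m)$ are constant. Lifting against the maps $b_l$ shows
that
\[ (p_0,p_1):PE_m\to E_m\times_{K(D_m)}E_m \]
is a trivial fibration. So $(\mathrm{id},j_mr_m)$ lifts to a map $E_m\to PE_m$
which restricts to $\delta j_m$ on $F(D_m)$. Together with $\delta i$, it
induces $H:Y\to PY$ with $p_0H=\mathrm{id}$ and $p_1H=ir$. By
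Proposition~\ref{prop:marked} and two-out-of-three, $ir$ is a weak equivalence.
So is its retract $i$.
\end{proof}

\begin{thm}\label{thm:anodyne}
For every coherator $C$, every anodyne map of $\Mod(C)$ is a weak equivalence.
\end{thm}

\begin{proof}
Choose a morphism $\Cst\to C$, over $\Theta$ in the categorical case. We factor
it through the colimit $C'$ of a sequence $\Cst=C'_0\to C'_1\to\cdots$ of
theories over $C$. In this construction, $E_m$ is a $\Cst$-model. Consider all
pairs $(u,w)$, where $u$ is an $m$-cell of some $F_{C'_l}(T)$ and
$w:E_m\to F_C(T)$ extends the image of $u$ along $j_m$. For each pair, add
generators of arity $T$, one for each attached cell of $j_m$, so as to extend
$u$ along $j_m$. Send them to $C$ by $w$. This defines $C'_{l+1}$. Its models
are thus the $C'_l$-models with a chosen extension of $u(c)$ along $j_m$, for
each $(u,w)$ and each diagram $c$. By construction, the maps
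$F_{C'}(T)\to F_C(T)$ are fibrations.

We use the following observation twice. Let $X\to Y$ be a morphism of
$C'$-models. Suppose that it factors in $\Mod(\Cst)$ as an injection $X\to Z$
followed by a fibration. \emph{Then $Z$ has a structure of $C'$-model for which
both factors are morphisms.} Indeed, proceed by induction on $l$. If $c$ lies
in $X$, use the extension of $u(c)$ chosen in $X$. Otherwise, lift along the
fibration the extension chosen in $Y$.

First, factor $F_{\Cst}(T)\to F_{C'}(T)$ in $\Mod(\Cst)$ as an anodyne map
followed by a fibration $Z\to F_{C'}(T)$. By the observation for
$X=\varnothing$, this fibration is a morphism of $C'$-models, so it has a
section under $T$. Thus $F_{\Cst}(T)\to F_{C'}(T)$ is anodyne, and is a weak
equivalence by Proposition~\ref{prop:standard}. By two-out-of-three over $K(T)$
and Lemma~\ref{lem:fib}, the maps $F_{C'}(T)\to F_C(T)$ are trivial fibrations.
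Since $C$ is free, $C'\to C$ then has a section $z$. Moreover,
$F_{C'}(T)\to K(T)$ is a trivial fibration. By the argument of \ref{par:inv},
a $C'$-model therefore has the same invertible cells whether it is restricted
to $\Cst$ or along $z$.

Second, let $i:X\to Y$ be anodyne in $\Mod(C)$. Regard it as a morphism of
$C'$-models and factor it in $\Mod(\Cst)$ as an anodyne map $X\to Z$ followed
by a fibration. Apply the observation and restrict along $z$. We obtain a
factorization of $i$ in $\Mod(C)$ as a weak equivalence followed by a
fibration. Since $i$ lifts against the second factor, it is a retract of the
first.
\end{proof}

\begin{coro}\label{coro:model}
For every coherator $C$, the category $\Mod(C)$ is a combinatorial model
category with the stated cofibrations, weak equivalences and fibrations. The
trivial cofibrations are the anodyne maps, and every object is fibrant.
\end{coro}

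\begin{proof}
Weak equivalences satisfy two-out-of-three and are closed under retracts.
Anodyne maps are cofibrations and weak equivalences. By Lemma~\ref{lem:fib},
the trivial fibrations are the weak equivalences having the right lifting
property against the $j_m$. These are the hypotheses of the recognition theorem
\cite[Theorem 2.1.19]{Hov}. Every object is fibrant because the $j_m$ have
retractions.
\end{proof}

\section{Grothendieck $\infty$-categories are $\Theta$-spaces}

Let $C$ be any coherator and let $\M$ be the $(\infty,1)$-category presented by
$M=\Mod(C)$. In the categorical case, put $\Xi=\Theta$ and let $\Seg$ be the
$(\infty,1)$-category of Segal $\Theta$-spaces. In the groupoidal case, let
$\Xi$ be the terminal category and let $\Seg$ be the $(\infty,1)$-category of
spaces. The functor $K:C\to M$ factors through $\Xi$. The functor $C\to\Xi$ is
full, because the maps $F(T)\to K(T)$ are trivial fibrations. We write
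$y:\Xi\to\Seg$ for the Yoneda embedding.

\begin{tparagr}{The nerve}
Maps to $K(T)$ extend uniquely along trivial cofibrations. For cofibrant $X$,
the space $\Map(X,K(T))$ is therefore the set $\Hom(X,K(T))$. Taking $X=F(S)$
shows that $K:\Xi\to\M$ is fully faithful. Since $F(T)$ is the homotopy colimit
of its disks, the formula
\[ NX=\Map(K(-),X) \]
defines a functor $N:\M\to\Seg$. It has a left adjoint $L$, with $Ly\simeq K$
and $NK\simeq y$.

We need to present this adjunction by a Quillen adjunction
$L:\A\rightleftarrows M:N$ in which all objects of $\A$ are fibrant. By
\cite[Proposition 2.3]{Dug}, a functor from a small category to a model
category extends, up to weak equivalence, to a left Quillen functor on
simplicial presheaves with the projective structure. The extension of $K$
descends to the left Bousfield localization $\A_0$ presenting $\Seg$.

Let $\A$ be the category of objects of $\A_0$ equipped with chosen extensions
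along a set of generating trivial cofibrations. Nikolaus \cite[Section 2]{Nik}
proved that, when trivial cofibrations are monomorphisms, this is a model
category with all objects fibrant. The forgetful functor $\A\to\A_0$ is a
monadic right Quillen equivalence which detects fibrations and weak
equivalences. The image in $M$ of each generating trivial cofibration has a
retraction. Choosing these retractions lifts the right adjoint $M\to\A_0$ to
$\A$. The lift has a left adjoint by the adjoint triangle theorem, and this is
the desired Quillen adjunction.
\end{tparagr}

\begin{lemma}\label{lem:R}
There is a left adjoint $R:M\to\A$ preserving cofibrations, with weak
equivalences $RF(T)\to NK(T)$ natural in $T\in C$. On cofibrant objects, $LR$
is connected to the identity by natural weak equivalences.
\end{lemma}

\begin{proof}
Define a colimit-preserving functor $R_0$ from globular sets to $\A$ by
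inductively factoring
\[ R_0(\partial D_m)\to R_0(D_m)\to NK(D_m) \]
as a cofibration followed by a trivial fibration. The map $R_0(T)\to NK(T)$ is
a weak equivalence, since $y(T)$ is the colimit of its disks in $\Seg$. It is
also a fibration: its source is fibrant, and by adjunction maps to its target
extend uniquely along trivial cofibrations. Lemma~\ref{lem:structure}, with $U$
initial, gives a $C$-structure on $R_0$. We obtain a left adjoint $R$ with
$RF=R_0$, which preserves cofibrations.

The adjoint maps $LRF(T)\to K(T)$ are weak equivalences, because the derived
counit is an equivalence at $K(T)$. Put $U=F\amalg LRF$, and define $V$ by
inductively factoring
\[ V(\partial D_m)\amalg_{U(\partial D_m)}U(D_m)\to V(D_m)\to K(D_m) \]
as a cofibration followed by a trivial fibration. The maps
$F\to V\leftarrow LRF$ are weak equivalences on disks, hence on all globular
sets by the gluing lemma. So $V(T)\to K(T)$ is a weak equivalence with rigid
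target, hence a trivial fibration. Lemma~\ref{lem:structure} now gives a left
adjoint $\bar V:M\to M$ with natural maps
$\mathrm{id}\to\bar V\leftarrow LR$. The three functors preserve colimits and
cofibrations, and the two maps are weak equivalences on each $F(\partial D_m)$
and $F(D_m)$. By induction on cell attachments and passage to retracts, they
are weak equivalences on all cofibrant objects.
\end{proof}

\begin{thm}\label{thm:compare}
The functor $N$ is an equivalence from $\M$ to the full subcategory
$\Loc\subset\Seg$ of objects local for the maps $R(j_m)$, $m\ge0$.
\end{thm}

\begin{proof}
Let $\ell:\Seg\to\Loc$ be the localization. By Lemma~\ref{lem:R}, the maps
$LR(j_m)$ are weak equivalences. Hence $N$ takes values in $\Loc$ and
$L\simeq L\ell$. In particular, $y(T)$ is local.

On cofibrant objects, $\ell R$ sends coproducts, pushouts along cofibrations
and transfinite composites of cofibrations to colimits. It inverts the $j_m$.
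It therefore inverts trivial cofibrations between cofibrant objects, and hence
all weak equivalences between them, by Ken Brown's lemma. So it induces a
functor $\bar R:\M\to\Loc$. This functor preserves coproducts and pushouts,
hence all colimits. Lemma~\ref{lem:R} gives $L\bar R\simeq\mathrm{id}$.

The same lemma gives equivalences $\bar RK(T)\simeq y(T)$, natural on $C$.
Mapping spaces between the $y(T)$ are discrete and $C\to\Xi$ is full, so these
equivalences are natural on $\Xi$. The colimit-preserving functors $\bar RL$
and $\ell$ thus agree on representables, and are equivalent. It follows that
$L|_{\Loc}$ is an equivalence. So is its right adjoint $N$.
\end{proof}

\begin{prop}\label{prop:local}
In the groupoidal case, $\Loc=\Seg$. In the categorical case, $\Loc$ consists
of the coinductively complete Segal $\Theta$-spaces.
\end{prop}

\begin{proof}
In the groupoidal case all cells are invertible, so the trivial cofibrations
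are also generated by the source maps $F(D_m)\to F(D_{m+1})$. The functor $R$
sends these to cofibrations between contractible objects. Hence $R(j_m)$ is a
weak equivalence.

In the categorical case, let $Y$ be an object of $\A$ and let $\Pi$ be the
right adjoint of $R$. The map $RF(\partial D_m)\to RF(D_m)$ is a cofibration
and $Y$ is fibrant. So a point of $Y_m$ whose boundary comes from $\Pi Y$ is
represented by a cell of $\Pi Y$ with that boundary. By the naturality in
Lemma~\ref{lem:R}, the identities and composites of $\Pi Y$ represent those of
$Y$. By coinduction, a cell of $\Pi Y$ is invertible if and only if the point
it represents is.

By Theorem~\ref{thm:FHM}(4), the identity-cell map therefore factors as
\[ Y_m\xrightarrow{\ r_m^*\ }\Map(RE_m,Y)\xrightarrow{\ w_m\ }Y_{m+1}^{\inv}, \]
with $w_m$ surjective on components. The cellular description of $E_m$
identifies the fibre of $w_m$ over $u$ with the space of witnesses for $u$ in
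$Y$. The object $Y$ is local if and only if all $r_m^*$ are equivalences. It
thus suffices to show that these fibres are contractible whenever $Y$ is either
local or coinductively complete.

Under either hypothesis, an invertible cell $u$ with source $x$ lies in the
component of an identity. Composition with $u$ is then an equivalence between
the relevant spaces of $(m+1)$-cells. So the space of pairs consisting of a
cell $u'$ and a path from $u'\circ u$ to $1_x$, with fixed boundary, is
contractible. The same holds on the other side.

If $Y$ is local, then $r_{m+1}^*$ identifies the space of such paths with the
space of cells $u'\circ u\to1_x$ equipped with a witness. The fibre is
therefore contractible. If $Y$ is coinductively complete, the space of such
paths is equivalent to the space of invertible cells $u'\circ u\to1_x$. The
fibre is the limit of the tower whose $d$-th stage consists of the first $d$
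layers of a witness, all cells $\lambda$ and $\rho$ being invertible. The stage
$d=0$ is a point and each map of the tower has contractible fibres. So the
limit is contractible.
\end{proof}

\begin{coro}\label{coro:n}
In the categorical case, $N$ identifies the full subcategory of $\M$ on the
models whose cells of dimension greater than $n$ are invertible with the
$(\infty,1)$-category of complete Segal $\Theta_n$-spaces.
\end{coro}

\begin{proof}
We have $NX(T)\simeq\Map(F(T),X)$, naturally on $C$. As in the previous proof,
a cell of $X$ is invertible if and only if the point of $NX$ it represents is.
So these models correspond to the coinductively complete $Y$ for which
$Y_m\to Y_{m+1}$ is an equivalence for all $m\ge n$.

A Segal $\Theta$-space has this last property if and only if it inverts the
units of the reflection $\Theta\to\Theta_n$. Such Segal $\Theta$-spaces are
thus the same as Segal $\Theta_n$-spaces. For them, the condition
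$Y_m\simeq Y_{m+1}^{\inv}$ is automatic when $m\ge n$. If this condition holds
for $m+1$, then an $(m+1)$-cell is invertible exactly when it has an inverse up
to paths with fixed boundary. The condition for $m$ is then the completeness
condition of \cite{Rezk}. By descending induction on $m$, the two notions of
completeness agree.
\end{proof}

\section{The folk model structures are induced by the weak ones}
\label{sec:strict}

\begin{thm}\label{thm:strict}
For every coherator $C$, the functor $\iota:\Str\to\Mod(C)$ is a fully faithful
right Quillen functor. It preserves and reflects weak equivalences and
fibrations.
\end{thm}

\begin{proof}
Being restriction along a morphism of theories, $\iota$ has a left adjoint. It
is fully faithful by \cite[Corollary 7.6]{Ara} in the groupoidal case, and
because $C\to\Theta$ is full in the categorical case. On strict objects, our
definition of weak equivalences is that of \cite{LMW} for \oo-categories, and
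is condition (4) of \cite[Proposition~1.8]{Ara} for \oo-groupoids. Trivial
fibrations are defined on both sides by the underlying globular maps.

In the categorical case, the folk fibrations are exactly the maps which lift
equivalences in all dimensions, by \cite{FHM3}. In the groupoidal case,
$\iota p$ is a fibration if and only if $p$ lifts against the set $J$ of source
inclusions between free strict \oo-groupoids on disks. These are trivial
cofibrations by \cite[Remark 4.9 and Theorem~6.1]{Ara}. It remains to see that
they generate. Factor a trivial cofibration $i$ as a relative $J$-cell complex
followed by a map $q$ such that $\iota q$ is a fibration. Then $q$ is a weak
equivalence, hence a trivial fibration by Lemma~\ref{lem:fib}. So $i$ is a
retract of the first factor.
\end{proof}

\begin{proof}[Proof of the main theorem]
Assertions (1), (2) and (4) are Corollary~\ref{coro:model},
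Theorem~\ref{thm:strict} and Corollary~\ref{coro:n}. The equivalence in (3) is
given by Theorem~\ref{thm:compare} and Proposition~\ref{prop:local}. Finally,
the left adjoint of $\iota$ sends the cofibrant object $F(T)$ to the free
strict object on $T$. The formula for $N\iota X$ follows from the Quillen
adjunction.
\end{proof}

\end{document}
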